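\documentclass[a4paper,oneside]{amsart}
\usepackage{amssymb,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E^1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}

\title{Extremal K\"ahler metrics on Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q26 (Primary) 14J45, 14L30 (Secondary)}
\keywords{Extremal metric, Fano threefold, Futaki character, Mabuchi constant, torus action}

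\begin{document}

\begin{abstract}
We show that a smooth Fano threefold carries a non-Einstein extremal K\"ahler metric in its first Chern class if and only if its Futaki character is non-zero. The main tool is a valuative existence criterion which applies to Fano manifolds with Mabuchi constant larger than one, toric or not. We also determine the Fano threefolds with a non-trivial Mabuchi soliton.
\end{abstract}

\maketitle

\section{Introduction}

A Fano manifold $X$ with non-zero Futaki character has no K\"ahler-Einstein metric. Calabi's substitute is an \emph{extremal} metric, one whose scalar curvature has holomorphic gradient \cite{Cal}. Its existence is characterized by a stability condition \cite{BJ3}, see also \cite{Li2,Has}. In contrast to the K\"ahler-Einstein case, this condition involves measures on the space of valuations rather than single valuations, and it is hard to check in examples.

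How hard depends on the \emph{Mabuchi constant} $M_X$, the maximum of the normalized potential of the extremal vector field. If $M_X<1$, then $c_1(X)$ contains an extremal metric exactly if $X$ has a Mabuchi soliton \cite{ALN}, and this can be tested on valuations \cite{HL}. If $M_X>1$, there is no Mabuchi soliton and this route is closed. Toric Fano manifolds with $M_X<1$ always have Mabuchi solitons \cite{Yao}, but six toric threefolds have $M_X>1$, and five of them are left undecided in \cite{NSY}. In dimension ten there are toric Fano manifolds without an extremal metric in $c_1(X)$ \cite{HSY}. For non-toric threefolds, the earlier work we know of concerns equations of soliton type: K\"ahler-Ricci solitons in \cite{IS,CaS,MW}, and weighted solitons on spherical threefolds in \cite{Del}.

In this paper we prove a criterion for extremal metrics which uses only single valuations and allows $M_X>1$ (Theorem~\ref{thm:crit}). We then settle the existence problem for all Fano threefolds with non-zero Futaki character. We use the numbering of Mori and Mukai. The symbol $2.26^*$ stands for the member of family 2.26 with non-reductive automorphism group.

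\begin{theorem}\label{thm:main}
A smooth Fano threefold $X$ has a non-Einstein extremal K\"ahler metric in $c_1(X)$ if and only if its Futaki character is non-zero. These are thirteen toric threefolds and the following ones, where $T$ is a maximal torus of automorphisms.
\begin{center}
\begin{tabular}{lcc@{\qquad\qquad}lcc}
\toprule
No.&$\dim T$&$M_X$&No.&$\dim T$&$M_X$\\
\midrule
$2.26^*$&$1$&$0.828$&$3.21$&$2$&$1.110$\\
$2.28$&$1$&$2.003$&$3.22$&$2$&$0.744$\\
$2.30$&$2$&$1.251$&$3.23$&$2$&$1.538$\\
$2.31$&$2$&$0.729$&$3.24$&$2$&$0.743$\\
$3.14$&$1$&$0.469$&$4.5$&$2$&$0.288$\\
$3.16$&$1$&$0.574$&$4.8$&$2$&$0.534$\\
$3.18$&$2$&$0.670$&&&\\
\bottomrule
\end{tabular}
\end{center}
All of them admit a Mabuchi soliton, except for $2.28$, $2.30$, $3.21$, $3.23$ and the six toric threefolds with $M_X>1$.
\end{theorem}

Decimal entries in our tables are rounded values of rational numbers, obtained by integrating piecewise polynomial functions.

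Section~\ref{sec:setup} recalls the stability condition and describes invariant valuations in terms of the torus quotient. Section~\ref{sec:crit} contains the criterion. Sections~\ref{sec:one} and~\ref{sec:two} treat torus actions of complexity at most one and of complexity two, and Section~\ref{sec:proof} collects the cases. A lemma on log canonical surface pairs is proved in the appendix.

\section{The relative Mabuchi functional}\label{sec:setup}

\subsection*{Weights and valuations}
Let $X$ be a Fano manifold of dimension $n$ and $T$ a maximal torus of automorphisms. It acts canonically on $R_m=H^0(X,-mK_X)$. A \emph{section of weight $u$} is an eigenvector $\sigma\in R_m$ with character $mu$. The weights lie in the moment polytope $P$. Integrals over $P$ refer to the Duistermaat-Heckman measure, normalized to have mass one. We write $x_\pm=\max(\pm x,0)$.

There is a unique affine function $g$ on $P$ with
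\[\int_P g=1,\qquad \int_P g\cdot u=0.\]
The potential of the extremal vector field is $1-g$, and $M_X=1-\min g$. The Futaki character vanishes if and only if $g=1$.

Let $\cV$ be the set of $T$-invariant divisorial valuations with rational values, including the trivial one, and let $A$ be the log discrepancy. For $\sigma\in R_m$ we put $v(\sigma)=\frac1m v(\dv\sigma)$. Fix a number $0<\alpha\le1$ not exceeding Tian's $\alpha$-invariant, so that
\[0\le v(\sigma)\le A(v)/\alpha.\]
For a rational cocharacter $\zeta$ of $T$, the \emph{twist} $v_\zeta\in\cV$ satisfies $v_\zeta(\sigma)-A(v_\zeta)=v(\sigma)-A(v)+\langle u,\zeta\rangle$, see \cite{Li1}.

Filtrations of $\bigoplus R_m$ are assumed to be multiplicative, linearly bounded and $T$-invariant. We describe them by their order function $\lambda$, again divided by $m$. For a rational interior point $u\in P$, let $e_\lambda(u)$ be the limit of the mean of $\lambda$ over an adapted basis of the sections of weight $u$. This is the mean of the concave transform over a slice of an Okounkov body, and it extends continuously to the interior of $P$ \cite{LM,BC}. For a continuous function $h$ on $P$ we set
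\[S_h(\lambda)=\int_P h\,e_\lambda=\lim_{m\to\infty}\frac1{\dim R_m}\sum_i h(u_i)\lambda(\sigma_i),\]
where $(\sigma_i)$ is an adapted basis of $R_m$ with weights $u_i$. Any two filtrations have a common adapted basis. For $v\in\cV$ let
\[\beta_h(v)=A(v)\int_Ph-S_h(v).\]
If $\int_Ph\cdot u=0$, then $\beta_h$ is invariant under twists.

\begin{definition}
A function $h$ with $\int_P h\cdot u=0$ has \emph{margin} $b>0$ if every element of $\cV$ has a twist $v$ with $\beta_h(v)\ge b\,A(v)$.
\end{definition}

\subsection*{Passing to the quotient}
Let $Y$ be a projective klt model of $\CC(X)^T$, and identify $X$ birationally with $Y\times T$. Let $\Omega$ be the product of a rational top form on $Y$, with divisor $K_Y$, and the invariant form on $T$. A section of weight $u$ has the shape $\sigma=f\chi^{mu}\Omega^{-m}$ with $f\in\CC(Y)$. We put
\[\Delta(\sigma)=\tfrac1m\dv f-K_Y+\Lambda(u).\]
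Here $\Lambda$ is a linear function with values in $\QQ$-Cartier divisors. In all our applications it will be chosen such that every $\Delta(\sigma)$ is effective.

The restriction $w$ of $v\in\cV$ to $\CC(Y)$ is divisorial or trivial. The number $A(v)-v(\sigma)$ depends only on the rational pluricanonical form $\sigma^{-1}$, so it can be computed on $Y\times T$. This gives
\begin{equation}\label{eq:quot}
v(\sigma)=A(v)-A_Y(w)+w(\Delta(\sigma))+\langle u,\zeta\rangle
\end{equation}
with $\zeta$ independent of $\sigma$. After a twist we have $\zeta=0$. Taking a section with $v(\sigma)=0$ then shows $A(v)\le A_Y(w)$. Let $S_u(w)$ be the limit of the mean of $w(\Delta(\sigma))$ over an adapted basis of weight $u$. We obtain the following test.

\begin{lemma}\label{lem:quot}
Suppose that $\int_Ph=1$, $\int_Ph\cdot u=0$ and $\int_P h\,S_u(w)\le(1-b)A_Y(w)$ for all divisorial valuations $w$ on $Y$. Then $h$ has margin $b$.\qed
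\end{lemma}

\subsection*{Non-Archimedean potentials}
Our references are \cite{BJ1,BJ2,BJ3,HL}. Let $\cH$ be the set of potentials of $T$-equivariant ample test configurations for $-K_X$. They are bounded functions on the Berkovich space of $X$. Let $\cE$ be the space of $T$-invariant potentials of finite energy. We use the following standard facts.

\begin{enumerate}
\item[(P1)] Every $\varphi\in\cE$ is the limit of a decreasing net in $\cH$. It is finite on $\cV$, and $\sup\varphi\le\varphi(v)+A(v)/\alpha$ for $v\in\cV$.
\item[(P2)] The weighted Monge-Amp\`ere measure $\MA_h(\varphi)$ and the energy $E_h(\varphi)$ are linear in $h$, and are defined for continuous $h$ by uniform approximation. For $h\ge0$ the measure is positive of mass $\int_Ph$, and $E_h$ is monotone and continuous along decreasing nets. Moreover, $E_h(0)=0$ and
\[E_h(\psi)\le E_h(\varphi)+\int(\psi-\varphi)\MA_h(\varphi).\]
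\item[(P3)] A filtration $\lambda$ has a potential $\varphi_\lambda\in\cE$ with $\varphi_\lambda(v)=\sup_\sigma(\lambda(\sigma)-v(\sigma))$ on $\cV$ and $E_h(\varphi_\lambda)=S_h(\lambda)$. Every $\varphi\in\cH$ arises in this way from $\lambda(\sigma)=\inf_{v\in\cV}(v(\sigma)+\varphi(v))$.
\item[(P4)] Let $\varphi,\psi\in\cE$ and $s,s'>0$. If $\psi\le s\varphi+s'A$ on $\cV$, then this holds wherever $A$ is finite.
\item[(P5)] The twist $\varphi_\zeta$ of a potential satisfies $(A+\varphi_\zeta)(v_\zeta)=(A+\varphi)(v)$.
\end{enumerate}
For (P4), note that passing from a divisorial valuation to its generic $T$-translate preserves the values of invariant potentials and does not increase $A$. Hence the inequality holds for all divisorial valuations. It extends to quasi-monomial ones by continuity, and to the others by retraction to snc models.

The relative Mabuchi functional of $(X,-K_X)$ is
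\begin{equation}\label{eq:mab}
\cM(\varphi)=\int\rho\,\MA_1(\varphi)-E_g(\varphi),\qquad\text{where }\rho=A+\varphi.
\end{equation}
It is invariant under twists and under adding constants.

\begin{theorem}[{\cite[Theorem~B]{BJ3}}]\label{thm:BJ}
The class $c_1(X)$ contains an extremal metric if and only if $\cM\ge0$ on $\cE$, with equality only for potentials of real product test configurations.
\end{theorem}

Let $J(\varphi)=\sup\varphi-E_1(\varphi)$. The function $J(\varphi_\zeta)$ is continuous and proper in the real cocharacter $\zeta$, and vanishes only if $\varphi_\zeta$ is constant. So an extremal metric exists as soon as there is an $\varepsilon>0$ with
\begin{equation}\label{eq:goal}
\cM(\varphi)\ge\varepsilon\inf_\zeta J(\varphi_\zeta)\qquad\text{for all }\varphi\in\cE.
\end{equation}
When proving this we always assume $\cM(\varphi)<\infty$, so that $A$ is finite almost everywhere for $\MA_1(\varphi)$.

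\section{An existence criterion}\label{sec:crit}

If $g>0$, one bounds $\cM$ from below by replacing $\rho$ with its infimum. If $g$ changes sign, this loses too much. We show that the first term of \eqref{eq:mab} compensates for the negative part of $g$, provided that this part has small mass. Put
\[c=\max g_-=(M_X-1)_+,\qquad\gamma=\int_Pg_-,\qquad q_n=\Big(\frac{n+1}{n+2}\Big)^{n+1}.\]

\begin{theorem}\label{thm:crit}
Let $X$ be a Fano manifold such that $g$ has margin $b$. For a number $0<t<1/(1+c)$ set
\[\tau=t\,\frac{1+\gamma}{1+\gamma/\alpha},\qquad\kappa=\tau^n\big(\tau q_n-(1-\tau)c\big).\]
If
\[\frac\gamma{1-t}<\kappa\qquad\text{and}\qquad\frac\gamma{1-t}+\gamma\Big(\frac1\alpha-1\Big)<b,\]
then $c_1(X)$ contains an extremal metric. In particular, this holds if $g\ge0$.
\end{theorem}

\subsection*{Comparing two valuations}
Given $v\in\cV$, choose an admissible flag on a smooth model of $\CC(X)^T$, starting with the divisor of $w$ if $w$ is non-trivial. Together with the weight, it defines an Okounkov body $O_v\subset\RR^n$ of $-K_X$. We give $O_v$ the Lebesgue measure of mass one. The weight is an affine map $O_v\to P$, by which we pull back functions. By \eqref{eq:quot}, the valuation $v$ is represented by an \emph{affine} function $G_v$ on $O_v$, with $\min G_v=0$ and $\max G_v\le A(v)/\alpha$.

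For $\varphi\in\cE$ and $v_0\in\cV$ we define
\[\Theta_h=\varphi(v_0)\int_Ph+S_h(v_0)-E_h(\varphi).\]

\begin{lemma}\label{lem:two}
For $h\ge0$ and every $v\in\cV$ we have
\[\Theta_h\ge\int_{O_v}h\cdot\big(\varphi(v_0)-\varphi(v)-G_v\big)_+\ge0.\]
\end{lemma}
\begin{proof}
By (P1) and (P2) we may assume $\varphi\in\cH$. Its filtration $\lambda$ is bounded above by the filtration $\lambda'=\min(v_0+\varphi(v_0),v+\varphi(v))$. Hence $E_h(\varphi)\le S_h(\lambda')$. A basis adapted to $v_0$ and $v$ is adapted to $\lambda'$, and its elements satisfy
\[v_0(\sigma)+\varphi(v_0)-\lambda'(\sigma)\ge\big(\varphi(v_0)-\varphi(v)-v(\sigma)\big)_+,\]
because $v_0(\sigma)\ge0$. Multiply by $h$, average over the basis and let $m\to\infty$.
\end{proof}

The set $\{G_v\le A(v)\}$ contains a homothetic copy of $O_v$ of ratio $\alpha$. So the lemma, with $h=1$ and $v_0$ trivial, shows that $\rho$ is bounded below on $\cV$.

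\begin{lemma}\label{lem:mass}
In the situation of Theorem~\ref{thm:crit}, the integral of $g_+$ over $\{G_v\le tA(v)\}$ is at least $\kappa$, for every $v\in\cV$.
\end{lemma}
\begin{proof}
Since $\beta_g(v)\ge0$, we have $S_{g_+}(v)=S_g(v)+S_{g_-}(v)\le(1+\gamma/\alpha)A(v)$. Thus $\bar S=S_{g_+}(v)/(1+\gamma)$ satisfies $\tau\bar S\le tA(v)$.

The convex body $\{(p,z)\mid p\in O_v,\ 0\le z\le g(p)\}$ has dimension $n+1$ and volume $1+\gamma$, and $\bar S$ is the value of $G_v$ at its barycenter. Let $O'=\{g\ge0,\ G_v\le\bar S\}$. Gr\"unbaum's inequality \cite{Gr} gives $\int_{O'}g\ge q_n$. Choose $p_0\in O_v$ with $G_v(p_0)=0$ and put $O''=(1-\tau)p_0+\tau O'$. Then $G_v\le tA(v)$ on $O''$, and
\[\int_{O''}g_+\ge\tau^n\int_{O'}\big(\tau g-(1-\tau)c\big)\ge\kappa.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Let $\varphi\in\cE$ and $\delta>0$. Add a constant such that $\inf_\cV\rho=0$, and choose $v_0\in\cV$ with $\rho(v_0)\le\delta$. Twisting $\varphi$ and $v_0$ simultaneously, and writing $a=A(v_0)$ for the twisted valuation, we arrange
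\begin{equation}\label{eq:norm}
\rho\ge0,\qquad-a\le\varphi(v_0)\le\delta-a,\qquad\beta_g(v_0)\ge ba.
\end{equation}
Put $\Theta=\Theta_{g_+}$. Lemmas~\ref{lem:two} and~\ref{lem:mass} give
\[t\rho+(1-t)\varphi=tA+\varphi\ge-a-\Theta/\kappa\]
on $\cV$, and by (P4) wherever $A$ is finite. Let $h=g_-+\varepsilon$, with $\varepsilon>0$ so small that $t(c+\varepsilon)\le1-t$. By (P2) with $\psi=0$,
\[E_h(\varphi)\ge\int\varphi\,\MA_h(\varphi)\ge-\int\rho\,\MA_1(\varphi)-\frac{\gamma+\varepsilon}{1-t}\Big(a+\frac\Theta\kappa\Big).\]
From \eqref{eq:norm} and (P1) we also get
\begin{align*}
-E_{g_+}(\varphi)&=\Theta-(1+\gamma)\varphi(v_0)-S_g(v_0)-S_{g_-}(v_0)\\
&\ge\Theta+\big(b-\gamma(1/\alpha-1)\big)a-(1+\gamma)\delta,\\
-E_1(\varphi)&=J(\varphi)-\sup\varphi\ge J(\varphi)-a/\alpha-\delta.
\end{align*}
Now insert $-E_g=E_h-E_{g_+}-\varepsilon E_1$ into \eqref{eq:mab}. The integrals of $\rho$ cancel. By our two assumptions, the coefficients of $\Theta$ and $a$ are positive for a small $\varepsilon$ independent of $\varphi$ and $\delta$. Hence $\cM(\varphi)\ge\varepsilon J(\varphi)-(1+\gamma+\varepsilon)\delta$. Letting $\delta\to0$ proves \eqref{eq:goal}.
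\end{proof}

\begin{corollary}\label{cor:three}
Let $X$ be a Fano threefold with $\alpha$-invariant at least $1/5$, such that $g$ has margin $b>8\gamma$. Then $c_1(X)$ contains an extremal metric in each of the following cases:
\begin{enumerate}
\item $M_X\le1.538$ and $\gamma\le0.0053$,
\item $M_X\le1.39$ and $\gamma\le0.01$.
\end{enumerate}
\end{corollary}
\begin{proof}
We have $q_3=0.4096$. In the first case $t=0.65$ gives $\tau>0.636$ and $\kappa>0.016>\gamma/(1-t)$. In the second case $t=0.7$ gives $\tau>0.673$ and $\kappa>0.045>\gamma/(1-t)$. In both cases $1/(1-t)+4<8$.
\end{proof}

\section{Torus actions of complexity at most one}\label{sec:one}

All threefolds of this section have $\alpha$-invariant at least $1/5$, by \cite{ChS}.

\subsection*{Toric threefolds}

\begin{proposition}\label{prop:toric}
Every smooth toric Fano threefold has an extremal metric in its first Chern class.
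\end{proposition}
\begin{proof}
Every $v\in\cV$ is a twist of the trivial valuation, so $g$ has arbitrarily large margin. By \cite[Table~2]{NSY} we have $M_X\le38/33$, with two exceptions $\mathcal D_1$ and $\mathcal E_1$.

Suppose that $1<M_X\le38/33$. The function $g+c$ is non-negative, has mean $M_X$ and has a log-concave distribution. Such a distribution is dominated in convex order by the exponential distribution of the same mean \cite{BP}. Hence $\gamma\le c^2/(2M_X)\le25/2508<0.01$.

For $\mathcal E_1$ the polytope projects onto the pentagon $\{|x|,|y|\le1,\ x+y\le1\}$, with fibres of length $2-p$, where $p=x+y$. One finds $g=(26496+17020p)/19651$ and $M_X<1.39$. For $p\le0$ the distribution of $p$ has density $\frac3{23}(4-p^2)\le\frac{12}{23}(p+2)$. This gives $\gamma<0.007$.

For $\mathcal D_1$ the polytope is $\{x_i\ge-1,\ |p|\le1,\ p+x_3\ge-1\}$, where $p=x_1+x_2+x_3$. Its volume is $25/3$, and
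\[g=\big(681520-726600\,p+99600(x_1+x_2)\big)/467581.\]
This is negative on a simplex at the vertex $(-1,-1,3)$. We get $M_X<1.53$ and
\[\gamma=\frac{244280^4}{200\cdot467581\cdot726600\cdot99600^2}<0.0053.\]
So Theorem~\ref{thm:crit} and Corollary~\ref{cor:three} cover all cases.
\end{proof}

\subsection*{Threefolds with a 2-torus}
Here $Y=\PP^1$. The sections of weight $u$ in $R_m$ form the space $H^0(\PP^1,\lfloor m\Psi(u)\rfloor)$, where $\Psi$ is the divisorial polytope of $-K_X$. For the nine threefolds we need, $\Psi$ was determined by S\"u\ss\ \cite[Section~5]{Su}. In each case it can be written as
\[\Psi(u)=-K_{\PP^1}+\Lambda(u)-\tfrac12\sum_{i=1}^3d_i(u)[p_i],\]
with $\Lambda$ linear of degree zero and with the functions $d_i\ge0$ of $u=(x,y)$ listed below. Put $D=2\deg\Psi=4-d_1-d_2-d_3$. The polygon $P$ is given by $D\ge0$ and the stated additional inequality, and the Duistermaat-Heckman measure is proportional to $D\,dx\,dy$. The table also gives $g$, up to a positive factor, and the numbers $a_i=\int_Pg\,d_i$.

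\begin{center}\small
\begin{tabular}{lllll}
\toprule
No.&$d_1,\ d_2,\ d_3$&inequality&$g$&$a_1,\ a_2,\ a_3$\\
\midrule
2.30&$|x|,\ |y|,\ 1$&$y\le1$&$49+20y$&.832, .503, 1\\
2.31&$|x|,\ |y|,\ \max(1,x+y)$&&$319+80(x+y)$&.658, .658, 1.066\\
3.18&$\max(1,|x|),\ |y|,\ 1$&$y\le1$&$102+35y$&1.224, .477, 1\\
3.21&$(x+1)_+,\ (y+1)_+,\ 2(x+y)_-$&$x+y\ge-1$&$64-35(x+y)$&1.118, 1.118, .450\\
3.22&$|x|,\ 2y_+,\ 1$&$|y|\le1$&$19+15y$&.870, .389, 1\\
3.23&as for 2.31&$y\le1$&see below&.704, .484, 1.052\\
3.24&$|x|,\ |y|,\ |x+y|$&$y\le1$&$21+8y$&.646, .509, .646\\
4.5&as for 3.21&$|x+y|\le1$&$82-25(x+y)$&1.120, 1.120, .415\\
4.8&$|x|,\ |x|,\ 2y_+$&$|y|\le1$&$112+65y$&.595, .595, .430\\
\bottomrule
\end{tabular}
\end{center}

Except for 3.23, a reflection symmetry of $D$ forces $g$ to depend on one variable only.

\begin{example}[Fano threefold 3.23]\label{ex:323}
The relevant Lebesgue integrals are as follows.
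\[\begin{array}{c|cccccc}
\psi&1&x&y&|x|&|y|&(x+y-1)_+\\\hline
\int\psi D&14&-13/6&-53/12&10&107/12&5/12\\
\int x\psi D&-13/6&169/15&-1/2&-58/15&-5/6&7/15\\
\int y\psi D&-53/12&-1/2&283/30&-71/30&-67/10&3/20
\end{array}\]
They give $g=28\,(190858+40765x+91520y)/4358949$ and the values $a_i$. The function $g$ is negative on a triangle with vertex $(0,-3)$, on which $D=3+y-|x|$. We obtain $M_X=6702605/4358949<1.538$ and
\[\gamma=\frac{83702^4}{6\cdot4358949\cdot50755\cdot91520\cdot132285}<0.0031.\]
\end{example}

\begin{proposition}\label{prop:one}
The nine threefolds in the table have extremal metrics in their first Chern classes.
\end{proposition}
\begin{proof}
The divisor $\Delta(\sigma)$ is the sum of $\frac12\sum d_i(u)[p_i]$ and a moving part of degree $D/2$. So $S_u(\ord_{p_i})=d_i/2+D/4$, and $S_u(\ord_p)=D/4$ for all other points $p$; compare \cite{IS}. The table shows that
\[1-\int_Pg\,S_u(\ord_{p_i})=\tfrac14(a_1+a_2+a_3-2a_i)>0.03.\]
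For the other points we get the larger value $\frac14(a_1+a_2+a_3)$. By Lemma~\ref{lem:quot}, $g$ has margin $0.03$. It is positive except for 2.30, 3.21 and 3.23. For the first two we have $M_X<1.26$ and $\gamma<0.0003$, and the third is Example~\ref{ex:323}. Now apply Theorem~\ref{thm:crit} and Corollary~\ref{cor:three}.
\end{proof}

\section{Torus actions of complexity two}\label{sec:two}

For the threefolds of this section $T=\CC^*$, by \cite{CPS}.

\subsection*{Blowing up a plane cubic}
A member of family 2.28 is the blowup of $\PP^3$ in a smooth plane cubic $C$. Blowing up a further point outside the plane gives family 3.14. We take $Y=\PP^2$. The sections of weight $u$ in $R_m$ are the ternary forms of degree $m(3-u)$ which vanish to order at least $mu_-$ along $C$. Here $P=[-1,3]$ for 2.28 and $P=[-1,1]$ for 3.14. Thus
\[\Delta(\sigma)=u_-C+(1-u/3-u_-)\,\Gamma(\sigma),\]
where $\Gamma(\sigma)$ is an effective $\QQ$-divisor of degree $3$. The Duistermaat-Heckman density is proportional to $(3-u-3u_-)^2$. This gives
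\[g=\tfrac{32}{4373}(178-105u)\quad\text{for 2.28},\qquad g=\tfrac{128}{241}(2-u)\quad\text{for 3.14}.\]
The weighted stability of these threefolds for the exponential weight is due to \cite{MW}. We need other weights.

\begin{lemma}\label{lem:cubic}
On these threefolds every $h>0$ with $\int_Ph\cdot u=0$ has a positive margin.
\end{lemma}
\begin{proof}
Assume $\int_Ph=1$ and put $a=\int_Ph\,u_-\in(0,1)$. Let $S(w)$ be the expected vanishing order of $-K_{\PP^2}$ along $w$. Then
\[A_Y(w)-\int_Ph\,S_u(w)=a\big(A_Y(w)-w(C)\big)+(1-a)\big(A_Y(w)-S(w)\big).\]
Both brackets are non-negative, since $(\PP^2,C)$ is log canonical and $\PP^2$ is K-semistable. A divisor of basis type for $-K_{\PP^2}$ contains $C$ with coefficient at most $1/3+o(1)$. Its remaining part $\Gamma'$ has $\Gamma'\cdot C\le9$, so $(\PP^2,C+\frac19\Gamma')$ is log canonical by inversion of adjunction. Hence $S(w)\le\frac13A_Y(w)+9(A_Y(w)-w(C))$. So nine times the first bracket plus the second is at least $\frac23A_Y(w)$, and Lemma~\ref{lem:quot} applies.
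\end{proof}

For 2.28 the negative part of $g$ is too large for Theorem~\ref{thm:crit}. We use a sharper estimate, which moves this part towards the origin. It is modelled on the radial convexity of the toric functional, cf.\ \cite{ZZ}. Let $s>1$, and let $h\ge0$ be a continuous function on $[-1,3]$ which vanishes for $u\le0$. Put
\[h^*(u)=s^2h(su)\Big(\frac{3-su}{3-u}\Big)^2\quad\text{for }0\le u\le3/s,\]
and $h^*=0$ elsewhere. Then $\int_Ph^*(u)k(u)=s\int_Ph(u)k(u/s)$ for every bounded measurable function $k$.

\begin{lemma}\label{lem:dilate}
Let $X$ belong to family 2.28, and let $\varphi\in\cE$ satisfy $\rho\ge0$. Then
\[E_h(\varphi)+(s-1)\int\rho\,\MA_h(\varphi)\ge E_{h^*}(\varphi).\]
\end{lemma}
\begin{proof}
Take $\varphi'\in\cH$ with $\varphi'\ge\varphi$. Let $\lambda$ be its filtration and $\rho'=A+\varphi'\ge0$. Define a filtration $\lambda^s\ge\lambda$ by
\[\lambda^s(\sigma)=\inf_{v\in\cV}\big(v(\sigma)-A(v)+s\rho'(v)\big).\]
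We only need rational $s$, and assume this. Let $0<u<3$ be rational and $u'=u/s$. A ternary form of sufficiently divisible degree defines sections $\sigma$ and $\sigma'$ of weights $u$ and $u'$, with the same divisor $\Gamma$. For every $v\in\cV$, formula \eqref{eq:quot} gives
\begin{equation}\label{eq:d1}
\lambda(\sigma')\le\rho'(v)-A_Y(w)+(1-u'/3)\,w(\Gamma)+u'\zeta.
\end{equation}
Averaging over a basis adapted to $\lambda$ and $w$, and using $S(w)\le A_Y(w)$, we get
\begin{equation}\label{eq:d2}
e_\lambda(u')\le\rho'(v)-(u'/3)A_Y(w)+u'\zeta.
\end{equation}
Multiply \eqref{eq:d1} by $p=(3-u)/(3-u')\in(0,1)$ and \eqref{eq:d2} by $s-p$. The right hand sides add up to
\[s\rho'(v)-A_Y(w)+(1-u/3)\,w(\Gamma)+u\zeta=v(\sigma)-A(v)+s\rho'(v).\]
Hence $\lambda^s(\sigma)\ge p\lambda(\sigma')+(s-p)e_\lambda(u')$. Averaging once more gives $e_{\lambda^s}(u)\ge s\,e_\lambda(u/s)$. By (P3), the potential $\psi'$ of $\lambda^s$ therefore satisfies
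\[E_h(\psi')\ge E_{h^*}(\varphi'),\qquad\varphi'\le\psi'\le s\varphi'+(s-1)A\ \text{ on }\cV.\]
As $\varphi'$ decreases to $\varphi$, the potentials $\psi'$ decrease to some $\psi\ge\varphi$ in $\cE$. We have $E_h(\psi)\ge E_{h^*}(\varphi)$, and $\psi-\varphi\le(s-1)\rho$ by (P4). The claim follows from (P2).
\end{proof}

\begin{proposition}\label{prop:plane}
All members of the families 2.28 and 3.14 have extremal metrics in their first Chern classes.
\end{proposition}
\begin{proof}
For 3.14 we have $g>0$, so Lemma~\ref{lem:cubic} and Theorem~\ref{thm:crit} apply.

For 2.28 take $s=9/5$ and $h=g_-+\varepsilon u_+$, and put $\tilde g=g+h-h^*$. Then $\int_P\tilde g\cdot u=0$. We claim that $\tilde g>0$ for small $\varepsilon>0$. This is clear outside $[0,5/3]$, so it suffices to show $g>(g_-)^*$ on this interval. With $z=3-su\ge0$ this reads
\[\tfrac1{243}(9+175z)(12+5z)^2>\tfrac{81}{25}(137-105z)_+\,z^2.\]
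It holds because $\frac{175}{243}>\frac{18}{25}$ and $2(12+5z)^2-9z(137-105z)=995z^2-993z+288>0$.

By Lemma~\ref{lem:cubic}, $\tilde g$ has some margin $b$. Normalize $\varphi$ and $v_0$ as in \eqref{eq:norm}, with $\tilde g$ in place of $g$. Since $(s-1)h\le1$ for small $\varepsilon$, Lemma~\ref{lem:dilate} gives
\[\cM(\varphi)\ge-E_{\tilde g}(\varphi)\ge\Theta_{\tilde g}+ba-\delta\int_P\tilde g.\]
By Lemma~\ref{lem:two} we have $\Theta_{\tilde g}\ge(\min\tilde g)\,\Theta_1$, and by (P1) we have $J(\varphi)\le\Theta_1+a/\alpha$. This proves \eqref{eq:goal}.
\end{proof}

\subsection*{Blowing up a twisted cubic}
Let $T$ act on $\CC^3$ such that the coordinates $z_1,z_2,z_3$ have weights $1,2,3$. Let $o$ be the origin, $C=\{(t,t^2,t^3)\}$ and $q=z_1z_3-z_2^2$. The threefold 3.16 is obtained from $\PP^3\supset\CC^3$ by blowing up $o$ and then the closure of $C$. The threefold $2.26^*$ is the blowup of the quadric $\{z_0z_4=q\}\supset\CC^3$ in the closure of $C$. So $R_m$ consists of the polynomials $f$ with $\mult_Cf\ge m$ such that
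\begin{itemize}
\item for 3.16: $\deg f\le4m$ and $\mult_of\ge2m$,
\item for $2.26^*$: $f$ is a polynomial of degree at most $3m$ in $z_1,z_2,z_3,q$.
\end{itemize}
For $f$ of weighted degree $\omega$ and with $\mult_of=\mu$ we put
\[x=(\omega-2\mu)/m,\qquad y=\mu/m-3.\]
The corresponding section has weight $u=\omega/m-6=x+2y$. Let $r=|y|$ for 3.16 and $r=\max(1,|y|)$ for $2.26^*$, and set
\[e=(y+r)/2,\qquad k=(-1-x-y)_+,\qquad D=3-|x|-r-k.\]
Let $\Pi$ be the polygon $\{D\ge0\}$, intersected with $\{|y|\le1\}$ in the case 3.16.

\begin{lemma}\label{lem:div}
The polynomial $f$ is divisible by $q^{\lceil me\rceil}(z_2-z_1^2)^{mk}$.
\end{lemma}
\begin{proof}
Write $f=q^if'$ with $q\nmid f'$. A general line on the cone $\{q=0\}$ passes through $o$ and through a second point of $C$. On it $f'$ has at least $\mu-2i+(m-i)_+$ zeros. It has at most $4m-2i$ zeros for 3.16, and at most $3m-i$ for $2.26^*$. This gives $i\ge my$ in both cases, and also $2i\ge m(y+1)$ in the second. So $i\ge me$.

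Next write $f=(z_2-z_1^2)^jf''$ with $j$ maximal. The restriction of $f''$ to $\{z_2=z_1^2\}$ is a non-zero polynomial in $z_1,z_3$ of weighted degree $\omega-2j$, divisible by $(z_3-z_1^3)^{(m-j)_+}$. So it contains a monomial of degree at most $\omega-2m$. Its order at $o$ is at least $\mu-j$. Hence $j\ge\mu+2m-\omega=m(-1-x-y)$.
\end{proof}

We will need the following Lebesgue integrals over $\Pi$.
\[\begin{array}{cc|cccccc}
&\psi&1&u&y&|x|&r&k\\\hline
3.16&\int\psi D&34/3&3&5/12&26/3&59/12&5/12\\
&\int u\psi D&3&61/3&167/30&73/15&43/30&-23/30\\\hline
2.26^*&\int\psi D&34/3&13/2&31/12&13/2&157/12&5/12\\
&\int u\psi D&13/2&139/3&213/10&13/3&307/30&-16/15
\end{array}\]

The field of invariants is generated by $\xi=z_1^2/z_2$ and $\eta=z_1z_3/z_2^2$. Let $Y$ be the toric surface for these coordinates with rays $(1,0)$, $(0,1)$, $(-1,0)$, $(-1,-2)$. Call the corresponding curves $B$, $Z_0$, $F$, $Z_\infty$. The morphism $\eta\colon Y\to\PP^1$ has smooth fibres $Z_t$ for $t\ne\infty$, and the fibre $2Z_\infty$. The singularities of $Y$ are two $A_1$-points, $B\cap Z_\infty$ and $F\cap Z_\infty$. Let $N$ be the closure of $\{\xi=1\}$. The cubic $C$ corresponds to the point $p=N\cap Z_1$.

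For a divisor $\Delta$ on $Y$, let $b_\Gamma$ be its coefficient along a curve $\Gamma$. Let $i_t$ be the local intersection number of $\Delta-b_BB$ with $B$ at $B\cap Z_t$.

\begin{lemma}\label{lem:surface}
Let $\Delta$ be an effective $\RR$-divisor on $Y$ with $\mult_p\Delta\ge1$. Let $\delta\ge0$ be such that $\Delta\cdot Z_0\le2+\delta$ and $\Delta\cdot B\le2+\delta$. Suppose that $i_t\le1$ for all $t$, and
\[b_B\le1,\qquad b_B+b_N\ge1+\delta,\qquad i_1\le b_B-\delta,\qquad2i_\infty\le b_B-2\delta.\]
Then $(Y,\Delta)$ is log canonical.
\end{lemma}

The proof is given in the appendix. We apply the lemma to bases adapted to two filtrations, a device due to Abban and Zhuang \cite{AZ} and used with weights in \cite{MW}.

\begin{proposition}\label{prop:twisted}
The threefolds $3.16$ and $2.26^*$ have extremal metrics in their first Chern classes.
\end{proposition}
\begin{proof}
With $\chi=z_2/z_1$ we have $z_1^iz_2^jz_3^l=\xi^{i+j+l}\eta^l\chi^\omega$. The form $dz_1\wedge dz_2\wedge dz_3$ is $\pm\xi^3\eta\chi^6$ times the invariant form of the three-dimensional torus. So the coefficients of $\Delta(\sigma)-\Lambda(u)$ along $B,Z_0,F,Z_\infty$ are the minima, over the monomials of $f$, of
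\[\frac{i+j+l}m-2,\qquad\frac lm,\qquad4-\frac{i+j+l}m,\qquad\frac jm-u.\]
For $2.26^*$ every monomial has degree between $\omega/3$ and $2m+\omega/3$. Hence all $\Delta(\sigma)$ are effective if we take $\Lambda(u)=uZ_\infty$ for 3.16, and $\Lambda(u)=u(Z_\infty+\frac13F-\frac13B)$ for $2.26^*$. They all have multiplicity at least one at $p$.

Fix a divisorial valuation $w$ on $Y$. Choose a basis of eigenvectors in $R_m$ adapted to $w$ and to $\mult_o$. The initial forms of its elements at $o$ are linearly independent. By Lemma~\ref{lem:div}, those with given $(x,y)$ have the shape
\begin{equation}\label{eq:initial}
z_1^{mx_-}z_3^{mx_+}q^{\lceil me\rceil}z_2^{mk}\cdot z_2^{d}\,\pi(\eta),\qquad d=mD-2(\lceil me\rceil-me),
\end{equation}
with a polynomial $\pi$ of degree at most $d/2$. So $(x,y)\in\Pi$, and there are at most $mD/2+1$ such elements. These bounds add up to $\frac{34}6m^3+O(m^2)$. Since $(-K_X)^3=34$, this is also $\dim R_m$ up to $O(m^2)$. Hence the points $(x,y)$ equidistribute with respect to $\frac3{34}D\,dx\,dy$. In particular,
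\[g=\tfrac{34}{1993}(61-9u)\ \text{ on }P=[-3,4],\qquad g=\tfrac{68}{17383}(278-39u)\ \text{ on }P=[-4,6],\]
for 3.16 and $2.26^*$ respectively. Both functions are positive.

Let $\Delta_m$ be the average of the divisors $\Delta(\sigma)$ over our basis, with weights proportional to $g(u)$. Its class tends to $-K_Y$, which has degree $2$ on $Z_0$ and on $B$. Moreover, $w(\Delta_m)\to\int_Pg\,S_u(w)$.

Write $\langle\psi\rangle=\frac3{34}\int_\Pi\psi\,gD$. The coefficient $b_B$ of $\Delta_m$ tends to $\langle1+y\rangle$, and $b_N\ge\langle k\rangle-o(1)$ by Lemma~\ref{lem:div}. The numbers $i_t$ are read off from the initial forms \eqref{eq:initial}. At any point of $\PP^1$, the vanishing orders of linearly independent polynomials of degree at most $d/2$ add up to at most $d^2/8+O(d)$. Hence, up to errors which tend to zero uniformly in $t$ and in the basis, we have $i_t\le\langle D/4\rangle\le3/4$ for $t\ne0,1,\infty$, and
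\[i_0\le\langle x_++D/4\rangle,\qquad i_1\le\langle e+D/4\rangle,\qquad2i_\infty\le\langle k+D/2\rangle.\]
The integrals listed above give the following values.
\[\begin{array}{c|ccccc}
&\langle1+y\rangle&\langle k\rangle&\langle x_++D/4\rangle&\langle e+D/4\rangle&\langle k+D/2\rangle\\\hline
3.16&0.963&0.049&0.849&0.645&0.943\\
2.26^*&0.961&0.054&0.637&0.855&0.686
\end{array}\]
So in the limit the conditions on $b_B$, $b_N$ and $i_t$ in Lemma~\ref{lem:surface} hold strictly, with $\delta=0$. Thus there is an $\varepsilon>0$, independent of $w$, such that $(Y,(1+\varepsilon)\Delta_m)$ is log canonical for large $m$. It follows that $\int_Pg\,S_u(w)\le A_Y(w)/(1+\varepsilon)$. By Lemma~\ref{lem:quot}, $g$ has a positive margin, and Theorem~\ref{thm:crit} applies.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

If the Futaki character vanishes, then an extremal metric in $c_1(X)$ has constant scalar curvature \cite{Cal}, so it is K\"ahler-Einstein.

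Suppose that it does not vanish. Then $T$ is non-trivial and $X$ is not K-semistable. The Fano threefolds with infinite automorphism group are classified in \cite{CPS}, and their K-stability is determined in \cite{ACC}. By these results, a threefold with non-trivial $T$ which is not K-semistable is one of thirteen toric threefolds or occurs in the table of Theorem~\ref{thm:main}. (Family 2.26 has exactly two members, and the one with reductive automorphism group is K-semistable.) Conversely, $g$ is non-constant in all these cases.

Propositions~\ref{prop:toric}, \ref{prop:one}, \ref{prop:plane} and~\ref{prop:twisted} provide the extremal metrics. They are not Einstein, as the Futaki character is non-zero. Finally, by \cite{ALN} a Fano manifold has a Mabuchi soliton if and only if $M_X<1$ and $c_1(X)$ contains an extremal metric. This gives the last statement.\qed

\appendix
\section{Log canonical pairs on the quotient surface}

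We prove Lemma~\ref{lem:surface}, using inversion of adjunction in the following form. Let $\Gamma$ be a curve with $b_\Gamma\le1$, and let $z\in\Gamma$ be a point at which $(Y,\Gamma)$ is plt. Then $(Y,\Delta)$ is log canonical at $z$ if the local intersection number of $\Delta-b_\Gamma\Gamma$ with $\Gamma$ is at most $1$ at a smooth point $z$, or at most $1/2$ at an $A_1$-point.

The curve $N$ is a section of $\eta$ with $N\sim B$ and $N^2=N\cdot B=1/2$. It meets $B$ only in the singular point $B\cap Z_\infty$.

\subsection*{Points of $B$}
Take $\Gamma=B$ and use $i_t\le1$ and $i_\infty\le1/2$. We also note that all fibres and $N$ meet $B$. So all fibres have coefficient at most one, and
\[b_{Z_1}\le i_1\le b_B-\delta,\qquad b_N\le2i_\infty\le b_B-2\delta.\]

\subsection*{Points outside $B\cup N$}
Take for $\Gamma$ the curve $Z_t$ through $z$. It meets $B$ and $N$ away from $z$. So the local intersection number at $z$ is at most $2+\delta-b_B-b_N\le1$ for $t\ne\infty$, and at most half of this for $t=\infty$.

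\subsection*{Points of $N\setminus B$}
Blow up $p$, with exceptional curve $E$, and denote strict transforms by a tilde. The crepant pullback $\Delta'$ of $\Delta$ is effective, since its coefficient along $E$ is $b_E=\mult_p\Delta-1$. Intersecting with $Z_1$ gives
\[\mult_p\Delta-b_{Z_1}\le2+\delta-b_B,\]
so $b_E\le1$. We have $\tilde N^2=-1/2$ and $\tilde Z_1^2=-1$, and $\Delta'$ has degree at most $1+\delta$ on both curves. It remains to treat the points $z$ of $\tilde N\cup E$ outside $\tilde B$.

If $z\in\tilde N$, take $\Gamma=\tilde N$. Subtracting the contribution of $\tilde B$, we see that the local intersection number is at most $1+\delta+b_N/2-b_B/2\le1$.

If $z=E\cap\tilde Z_1$, take $\Gamma=\tilde Z_1$. In the same way we get the bound $1+\delta+b_{Z_1}-b_B\le1$.

For any other point of $E$, take $\Gamma=E$. The local intersection number is at most $\mult_p\Delta-b_{Z_1}-b_N\le2+\delta-b_B-b_N\le1$.\qed

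\end{document}
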